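\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\epsilon}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\FF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Universality of near-critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider any finite-range planar model that has the scaling limit of critical percolation, and perturb it by an arbitrary local, periodic and monotone rule acting with small probability. We prove that every scaling limit of the perturbed model is either degenerate or a member of the one-parameter family constructed by Garban, Pete and Schramm for the triangular lattice. The same holds jointly for nested perturbations. No correlation inequality, finite-energy property, self-duality or rotational symmetry is assumed. Thus universality at the critical point implies universality throughout the critical window.
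\end{abstract}

\section{Introduction}

Color each cell of the honeycomb lattice black with probability $p$ and white otherwise, independently. When $p=1/2$, the picture has a conformally invariant scaling limit \cite{Sm,CN}. Other limits appear if $p$ depends on the size $N$ of the window of observation. Building on Kesten's work \cite{Ke}, Nolin and Werner \cite{NW} showed that the limit of an interface is SLE(6), or is degenerate, or has a near-critical law which is singular with respect to SLE(6); see also \cite{CJM}.

Following a proposal of Camia, Fontes and Newman \cite{CFN}, Garban, Pete and Schramm \cite{GPS1,GPS2} identified the near-critical limits. Let $\alpha(N)$ be the critical four-arm probability, put $r(N)=1/(N^2\alpha(N))$, and couple monotonically the configurations with parameters $1/2+\lambda r(N)$. After rescaling by $N$, they converge jointly in the quad-crossing topology of \cite{SS} to the \emph{near-critical ensemble} $(\omega_\infty(\lambda))_{\lambda\in\mathbb R}$. Convergence of the loops was recently obtained by Yao \cite{Ya}. We let $\omega_\infty(+\infty)$ and $\omega_\infty(-\infty)$ be the configurations in which all quads, respectively none, are crossed. The probability $\varphi(\lambda)$ that $\omega_\infty(\lambda)$ crosses the unit square from left to right is an increasing homeomorphism from $[-\infty,\infty]$ onto $[0,1]$.

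At the end of their paper, Nolin and Werner point out that universality in the strong sense, where different models have exactly the same limit, could fail away from the critical point. Indeed, raising $p$ is only one way to leave criticality. One may also add bridges, blacken certain local patterns or insert obstacles, and one may start from another model. The singularity theorem says that a perturbation leaves a trace at every small scale, and conformal invariance is no longer there to identify the limit. The one comparison with another model that we know of is the recent preprint \cite{O3}, which derives the near-critical limit of Voronoi percolation from Cardy's formula for that model \cite{O2}. It relies on an expansion in the independent colors and on arm estimates proved for Voronoi percolation.

We shall prove that the limit remembers nothing about the model or the perturbation except one number.

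Fix a lattice $\Gamma\subset\mathbb R^2$ of covolume one, a polygon $H$ whose translates by $\Gamma$ tile the plane, and a range $h$. A \emph{local coloring} is a random set of black points $\omega=\bigcup_{x\in\Gamma}\omega[x]$, where
\[
\omega[x]=x+\phi\big((\xi_{x+y})_{y\in\Gamma,\,|y|\le h}\big).
\]
Here the $\xi_x$ are i.i.d.\ with values in any space, and the values of $\phi$ are finite unions of compact convex subsets of $H$. Local colorings are \emph{nested} if they are built from the same variables and the inclusions hold in each cell. In a sequence of local colorings, $\phi$ and the law of $\xi_0$ may depend on $n$. We call a sequence \emph{critical} if on all scales tending to infinity it converges to critical percolation; the precise meaning is given in Section \ref{prel}.

\begin{theorem}\label{main}
Let $\omega_n^1\subset\dots\subset\omega_n^k$ be nested local colorings. Suppose that one of the $k$ sequences is critical and that $P(\omega_n^1[0]\ne\omega_n^k[0])\to0$. Let $N_n\to\infty$, and suppose that the probability that $\omega_n^j$ crosses $[0,N_n]^2$ from left to right tends to $\varphi(\lambda_j)$, where $\lambda_j\in[-\infty,\infty]$. Then
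\[
(\omega_n^1/N_n,\dots,\omega_n^k/N_n)\longrightarrow(\omega_\infty(\lambda_1),\dots,\omega_\infty(\lambda_k))
\]
in law, for the quad-crossing topology.
\end{theorem}

The last assumption always holds along a subsequence, so this describes all possible limits. Here are some consequences.
\begin{itemize}
\item Let $(\omega_p)$ be any nested family of local colorings such that $\omega_{p_c}$ is critical and $P(\omega_p[0]\ne\omega_{p_c}[0])\to0$ as $p\to p_c$. Then all its limits as $p\to p_c$ and $N\to\infty$ belong to the ensemble of the triangular lattice.
\item On the triangular lattice, every finite-range enhancement or diminishment in the sense of \cite{AG}, activated with vanishing probability, has in the limit the same effect as a change of $p$. Grouping cells into blocks, one sees that this is also true of independent obstacles of diameter at most $h_n=o(N_n)$ and density $o(h_n^{-2})$, of any polygonal shape.
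\item The convergence of critical bond percolation on $\mathbb Z^2$ to CLE(6), which is proved in the preprint \cite{O1}, implies that its critical window converges to the same ensemble, when it is parametrized by the crossing probability of a square.
\item The laws of the $\omega_\infty(\lambda)$ are mutually singular by Aumann's extension \cite{Au} of \cite{NW}. Hence each perturbation covered by the theorem either disappears in the limit or produces a singular law.
\end{itemize}

The idea of the proof is the following. We switch the perturbation on in a proportion $t$ of the cells, and we also add black squares of small macroscopic size, with intensity $s$. When an annulus is crossed by exactly two black clusters, the outside only learns whether they are joined inside. From far away, switching a cell and adding a square therefore have proportional effects. This gives an approximate transport equation $\partial_tF\approx\kappa(t)\,\partial_sF$, with the same $\kappa$ for all crossing probabilities $F$. Along its characteristics, the perturbation is exchanged for squares. The effect of macroscopic squares depends only on the critical scaling limit, so it is the same for all models.

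Comparing two partial derivatives is the method of Aizenman and Grimmett \cite{AG}, but we need the factor $1+o(1)$ where they need a constant. The comparison of a pivotal site with a pivotal square comes from \cite{GPS1} and is also central in \cite{O3}. The difficulty here is that the interpolating models have no FKG inequality, so that the usual construction of arms is not available. We recover a form of Kesten's arm separation from weak closeness to critical percolation alone. To do so, we use the factorization theorem of Schramm and Smirnov \cite{SS} to transfer conditional probabilities from the continuum to the lattice.

\section{Preliminaries}\label{prel}

We write $B(z,R)=z+[-R,R]^2$, and $A(z;r,R)$ for the closed annulus between $\partial B(z,r)$ and $\partial B(z,R)$. The center is often omitted. To \emph{fill} a box is to make it black, and to \emph{delete} it is to make its interior white. A \emph{crossing cluster} of an annulus or half-annulus is a component of its black part that meets both the inner and the outer boundary. Their number is denoted by $\nu(A)$ or $\nu(r,R)$.

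A \emph{test} is a collection $\tau=(D;U_1,\dots,U_j)$ with $j\ge2$. Here $D$ is a finite union of closed axis-parallel rectangles, each $U_i\subset D$ is a finite union of such rectangles and of axis-parallel segments, and $U_1\cap U_2=\emptyset$. The \emph{lines} of $\tau$ are the horizontal and vertical lines through all corners and endpoints. The \emph{count} of a coloring $\omega$ is the number of components of $\omega\cap D$ that meet every $U_i$. When $j=2$, the event that the count is positive is a \emph{connection event}. Two colorings, one contained in the other, \emph{agree on} $\tau$ if inclusion induces a bijection between their counted components.

For critical percolation on the triangular lattice, the counts converge jointly in the scaling limit, and their limits are functions of the quad-crossing limit (see \cite{CN}, \cite[Section 2]{GPS1} and \cite[Theorem 6.10]{HS}). Let $\PP$ be the limiting law. A sequence $(\omega_n)$ is \emph{critical} if, for all points $z_n$ and all $R_n\to\infty$, the counts of $(\omega_n-z_n)/R_n$ converge jointly in law to $\PP$. For bond percolation on $\mathbb Z^2$, this follows from convergence of the loops as it does on the triangular lattice, by the Russo--Seymour--Welsh (RSW) estimates.

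A \emph{cylinder function} of a region $A$ is a bounded function of finitely many counts of rational tests contained in the interior of $A$. These functions generate a $\sigma$-field $\FF_A$. We put $\pi(M)=\PP(\nu(1,M)\ge2)$. We shall use the following known properties, all of which concern the triangular lattice and its limits.

\begin{enumerate}
\item \emph{Exponents} \cite{SW,No}. We have $\pi(M)=M^{-5/4+o(1)}$, $\pi(M)\pi(M')\asymp\pi(MM')$ and $\PP(\nu(1,M)\ge3)=M^{-35/12+o(1)}$. The probability that a half of $A(1,M)$ has two crossing clusters, or has one that avoids the median bounding this half, is $M^{-2+o(1)}$.

\item \emph{Extension of arms} \cite{Ke}, \cite[Section 4]{No}. Let $A=A(1/\Lambda,1)$. Let $E_M$ be the event that $[-3M,3M]\times[-M,M]$ is crossed horizontally once the hole of $A$ is filled, while $[-M,M]\times[-3M,3M]$ is not crossed horizontally once the hole is deleted. For all $\Lambda>1$ and $\eta>0$, there is $c>0$ such that for all $M\ge2$,
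\[
\PP\big(\nu(A)=2\text{ and }\PP(E_M\mid\FF_A)<c\,\pi(M)\big)\le\eta .
\]
The same holds for $A=A(1,\Lambda)$ and $E_M=\{\nu(1/M,\Lambda)\ge2\}$. This is the separation lemma: outside an event of small probability, the arms in $A$ have well-separated ends, and RSW and FKG then prolong them. The same construction shows that filling $B(1)$ changes the connections within $B(M)$ between points of $\partial B(M)$ with probability at least $c\,\pi(M)$, and so does deleting it.

\item \emph{Mixing} \cite[Section 3]{GPS1}. For fixed $M_1$, the $\sigma$-fields of $A(1,M_1)$ and $A(M_2,M_1M_2)$ become independent in total variation as $M_2\to\infty$, under $\PP(\,\cdot\mid\nu(1,M_1M_2)\ge2)$. The coupling in \cite{GPS1} is stated for arms starting from arbitrary ``faces''. Such faces are produced, with conditional probability close to one, by exploring the interfaces in a thick annulus around $B(M_1)$.

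\item \emph{Factorization} \cite[Theorem 1.19]{SS}. If an annulus $Z$ is cut into finitely many concentric annuli, then the counts of tests in $Z$ are measurable, up to null sets, with respect to the $\sigma$-fields of the pieces. These $\sigma$-fields are independent.

\item \emph{The critical window} \cite{Ke,No,GPS2}. At parameter $1/2+\lambda r(N)$, the four-arm probability up to distance $R\le N$ is comparable to $\alpha(R)$, uniformly for bounded $\lambda$. The joint laws of connection events at finitely many values of $\lambda$ converge, and the limits are continuous in these values and in the positions of the lines. (For tests other than quads, convergence along some fixed sequence of $N$'s is enough for us.) Finally, $\omega_\infty(\lambda)/C$ has the law of $\omega_\infty(C^{3/4}\lambda)$, and $\omega_\infty(\lambda)\to\omega_\infty(\pm\infty)$ as $\lambda\to\pm\infty$.
\end{enumerate}

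The decimal exponents below are chosen for convenience and are not optimal.

\section{Pivotal events}

\subsection{Local modifications}

Let $\sigma^-\subset\sigma^+$ be two colorings that coincide outside the interior of $B(r)$. We say that this modification is \emph{visible at radius} $R\ge r$ if the components of $\sigma^-\cap B(R)$ and of $\sigma^+\cap B(R)$ induce different partitions of the black points of $\partial B(R)$. We make three deterministic observations.

\medbreak\noindent
(a) A path between points of $\partial B(R')$ can enter and leave a smaller concentric box only through crossing clusters. So a modification visible at radius $R'$ is visible at every radius $R\in[r,R')$, and then $\nu(R,R')\ge2$.

\medbreak\noindent
(b) If $\nu(r,R)=2$, the partition of $\partial B(R)$ is determined by the coloring of the annulus and by whether its two crossing clusters are joined in $B(R)$. We call this bit the \emph{state} of the annulus. Filling and deleting the hole give the two possible partitions.

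Suppose that a larger annulus shares a boundary with $A(r,R)$ and has at least two crossing clusters. Each of them contains a crossing cluster of $A(r,R)$, so there are exactly two. Moreover, the two annuli have the same state. This is clear if they share the outer boundary. If they share the inner one, note that when the clusters are not joined in $B(R)$, every passage of a path through $B(R)$ can be rerouted within $A(r,R)$.

\medbreak\noindent
(c) Call a test \emph{flat} in $B(R)$ if each of its sets contains this box or misses it. Call it \emph{straight} if, for some median of the box, the intersections may also be this median or a closed half bounded by it. A test is flat if none of its lines meets the box, and straight if only one does and it passes through the center. In both cases every counted component leaves the box, because $U_1\cap U_2=\emptyset$. Hence $\sigma^-$ and $\sigma^+$ agree on a flat test unless the modification is visible at radius $R$.

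Let $W(r,R)$ be the event that $A(r,R)$ or one of its four halves has two crossing clusters, or that a half has a crossing cluster avoiding the median. \emph{If $W(r,R)$ fails, then $\sigma^-$ and $\sigma^+$ agree on every test that is straight in $B(R)$.} Indeed, remove the interior of $B(r)$ from $D$. Among the black components that leave $B(R)$, at most one touches $B(r)$. That one meets the median, hence every $U_i$ that meets $B(R)$. Putting back either coloring of $B(r)$ can only attach to it pieces contained in $B(R)$. This merges no two such components and does not change which sets $U_i$ they meet.

\subsection{Colorings close to the critical one}

From now on, all colorings are functions of independent variables attached to the sites of $\Gamma$. Enumerate the rational tests. A coloring $\sigma$ is \emph{$\eps$-critical at scale $R$ around $z$} if:
\begin{itemize}
\item the joint law of the first $\lceil1/\eps\rceil$ counts of $(\sigma-z)/R$ is within $\eps$ of their law under $\PP$, in total variation;
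\item the color of each point $y$ is determined by the variables within distance $\eps\max(R,|y-z|)$ of $y$.
\end{itemize}
We call the second condition \emph{locality}. Any other coloring considered together with $\sigma$ is assumed to satisfy it too.

\begin{lemma}\label{arms}
There are $\eps_0>0$ and $C$ such that $P(W(r,R))\le C(r/R)^{1.2}$ whenever $\sigma$ is $\eps_0$-critical around the center at all scales in $[r,R]$.
\end{lemma}

\begin{proof}
By property 1, choose an integer $M$ with $\PP(W(1,M))\le\frac12(4M)^{-1.2}$. The event $W(r,R)$ implies $W(r_j,Mr_j)$ for all $r_j=(4M)^jr\le R/M$. If $\eps_0$ is small, these events are independent and each has probability at most $(4M)^{-1.2}$.
\end{proof}

The next lemma lets us condition on microscopic information. Let $Z$ be an annulus with rational radii. Let $A\subset Z$ be a concentric rational annulus along one boundary of $Z$, or the union of two disjoint such annuli. Let $E$ be an event determined by finitely many counts of rational tests in $Z$.

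\begin{lemma}\label{transfer}
Let $\eta>0$, and let $\psi$ be a cylinder function of $A$ with $\EE|\psi-\PP(E\mid\FF_A)|\le\eta$. There is $\eps>0$ such that the following holds when $\sigma$ is $\eps$-critical at scale $R$ around $z$, all objects being transported by $y\mapsto z+Ry$. Let $Y\in[0,1]$ be determined by $\sigma$, and possibly other colorings, outside the interior of $Z\setminus A$. Suppose that $Y$ vanishes off an event $G$ independent of $\sigma\cap Z$. Then
\[
\big|E[Y1_E]-E[Y\psi]\big|\le2\eta\,P(G).
\]
\end{lemma}

\begin{proof}
By property 4, there are finite vectors $X$ and $X'$ of counts in the interiors of $A$ and $Z\setminus A$, and a function $\chi$ with values in $[0,1]$, such that $\EE|1_E-\chi(X,X')|\le\eta/4$. Put $\bar\chi(x)=\EE\chi(x,X')$. Then $\EE|\bar\chi(X)-\psi|\le5\eta/4$. These two bounds involve finitely many counts, so they hold for $\sigma$ up to errors $O(\eps)$. Since $Y\le1_G$,
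\[
E\big[Y|1_E-\chi(X,X')|\big]+E\big[Y|\bar\chi(X)-\psi|\big]\le(3\eta/2+O(\eps))P(G).
\]
By locality, $X'$ is independent of $(X,Y)$ when $\eps$ is small. Its law is within $\eps$ of its law under $\PP$, so $|E[Y\chi(X,X')]-E[Y\bar\chi(X)]|\le\eps P(G)$.
\end{proof}

\subsection{Separation}

Fix a center and radii $R_0\le R_1$. We consider two families of events.

First, let $\sigma^-\subset\sigma^+$ be random colorings that equal $\sigma$ outside the interior of $B(R_0)$. Let $I(R)$ be the event that the modification is visible at radius $R$, and put $u(R)=P(I(R))$. Let $J(R)$ be the event that $\sigma^+$ crosses $[-3R,3R]\times[-R,R]$ horizontally while $\sigma^-$ does not cross $[-R,R]\times[-3R,3R]$ horizontally. On $J(R)$, the modification changes the horizontal crossing of $B(z,2R)$ for every $z\in B(R)$. In particular $J(R)\subset I(R)$.

Second, let $f$ be the indicator of a finite intersection of connection events. Let $V(R)$ be the event that filling and deleting $B(R)$ give different values of $f$, and put $v(R)=P(V(R))$. In the next statement, the tests of $f$ are assumed to be flat in $B(R_1)$.

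\begin{prop}\label{sep}
There is an absolute constant $C$, and for each integer $M\ge2$ there is $\eps(M)>0$, with the following property. If $\sigma$ is $\eps(M)$-critical at all scales in $[R_0,R_1]$, then for $R_0\le R\le R'\le R_1$,
\begin{align}
u(R)&\le C(R'/R)^{1.26}\,u(R')+C(R_0/R)^{2.9}\,u(R_0),\label{grow}\\
u(R)&\le C\,P(J(MR))/\pi(M)+C(R_0/R)^{2.9}\,u(R_0),\label{out}\\
v(R)&\le C\,v(R/M)/\pi(M)+C(R/R_1)^{2.9}\,v(R_1).\label{in}
\end{align}
\end{prop}

What matters is that $C$ does not depend on $M$, and that the exponent in the error terms is larger than $2$.

\begin{proof}
Since $35/12>2.9$, we can fix an integer $\Lambda\geq 4$ such that $\PP(\nu(2,\Lambda)\ge3)\le\theta/4$, where $\theta=\Lambda^{-2.9}$. We may assume $u(R)>0$. Put $r_j=\Lambda^jR$ for $j\ge j_0$, where $r_{j_0}\in[R_0,\Lambda R_0)$. Call $j$ \emph{slow} if $u(r_{j+1})\ge\theta u(r_j)$.

We claim that there is an absolute $c_1>0$ such that, if $j$ is slow and $r_j\le R_1$, then
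\begin{equation}\label{slow}
P(J(M'r_{j+1}))\ge c_1\pi(M')\,u(r_j)
\end{equation}
for any integer $M'\ge2$, provided $\eps$ is small in terms of $M'$. Let $A=A(2r_j,r_{j+1})$ and $G=I(r_j)$, and let $Y$ be the indicator of $I(r_{j+1})\cap\{\nu(A)=2\}$. By (a) and independence,
\[
E[Y]\ge u(r_{j+1})-P(G)P(\nu(A)\ge3)\ge\theta P(G)/2.
\]
By (b), the event $J(M'r_{j+1})$ occurs if $Y=1$ and the event $E_{M'}$ of property 2 occurs. Apply that property with $\eta=\theta/16$, which gives an absolute constant $c$. Choose a cylinder function $\psi\ge0$ within $c\,\pi(M')\theta/64$ of $\PP(E_{M'}\mid\FF_A)$ in $L^1$. By Markov's inequality, the event $\{\nu(A)=2,\ \psi<c\,\pi(M')/2\}$ has probability at most $\theta/8$ under $\PP$. For $\sigma$, it has probability at most $\theta/4$ and is independent of $G$. Thus $E[Y\psi]\ge c\,\pi(M')\theta P(G)/8$, and Lemma \ref{transfer} gives \eqref{slow}.

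We next show that slow indices recur. Put $w_j=\Lambda^{1.26j}u(r_j)$, so that $w_{j+1}\le\Lambda^{1.26}w_j$. By \eqref{slow} and property 1, there is an absolute $k_0$ such that $w_{j+k_0+1}\ge\Lambda^2w_j$ whenever $j$ is slow and $r_j\le R_1$. Suppose also $w_j>0$, and let $i$ maximize $w$ on $[j+1,j+k_0+1]$. Then $i>j+1$. The index $j'=i-1$ lies in $(j,j+k_0]$, it is slow because $w_{j'}\le w_i$, and $w_{j'}\ge\Lambda^{-1.26}w_i\ge w_j$.

If no index in $[j_0,-1]$ is slow, then $u(R)\le C(R_0/R)^{2.9}u(R_0)$ and there is nothing more to prove. Otherwise we obtain a chain of slow indices that starts in $[j_0,-1]$, has gaps at most $k_0$, continues until the radius exceeds $R_1$, and along which $w$ does not decrease. Let $j\ge-k_0$ be its last negative member. Then $u(r_j)\ge u(R)$, and \eqref{slow} with $M'=M\Lambda^{-j-1}$ gives \eqref{out}. If $j'$ is the first member with $r_{j'}\ge R'$, then $u(R')\ge u(r_{j'})$ and $w_{j'}\ge w_j$, which gives \eqref{grow}.

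For \eqref{in}, we run the same argument inward. Take $r_j=\Lambda^{-j}R$, starting in $(R_1/\Lambda,R_1]$, and replace $u$ by $v$. Take $A=A(r_{j+1},r_j/2)$ and $G=V(r_j)$, and let $Y$ be the indicator of $V(r_{j+1})\cap\{\nu(A)=2\}$. We have $V(r_{j+1})\subset G\cap\{\nu(A)\ge2\}$. By (b), $V(r_{j+1}/M')$ occurs if $Y=1$ and $\nu(r_{j+1}/M',r_j/2)\ge2$. The inward version of property 2 then gives $v(r_{j+1}/M')\ge c_1\pi(M')v(r_j)$ for slow $j$, and the rest is unchanged.
\end{proof}

We decrease $\eps_0$ so that $\eps_0\le\eps(2)$.

\section{The correlation length of a perturbation}

We say that $(\omega_n)$ is \emph{critical below} $N_n$ if for each $\eps>0$ there are $R_0$ and $\ell>0$ such that, for large $n$, the coloring $\omega_n$ is $\eps$-critical around every point at all scales in $[R_0,\ell N_n]$. A critical sequence is critical below any $N_n\to\infty$, as one sees by extracting a subsequence. Two nested sequences \emph{agree below} $N_n$ if for each test $\tau$ and each $\eps>0$, they agree on $z+R\tau$ with probability at least $1-\eps$, for large $n$, all $z$ and all $R$ in such a range.

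Let $\omega_n$ be critical below $N_n$, and let $\omega'_n$ be nested with it, in either direction. Assume that $q_n=P(\omega_n[0]\ne\omega'_n[0])\to0$. We often drop the index $n$. Give the sites independent uniform labels, and let $\sigma_t$ use $\omega'[x]$ in the cells of label at most $t$ and $\omega[x]$ in the others. This is a local coloring, with $\sigma_0=\omega$ and $\sigma_1=\omega'$.

The \emph{switch} at $x$ is the modification that exchanges $\omega[x]$ and $\omega'[x]$. Let $u_t(R)\le q_n$ be the probability that it is visible at radius $R$ in $\sigma_t$; it does not depend on $x$. For radii too small to surround the cell, set $u_t(R)=q_n$. Finally, put
\[
m_t(R)=\sum_{j\ge0,\ 2^j\le R}4^j\,u_t(2^j),\qquad m(R)=\int_0^1m_t(R)\,dt .
\]
Note that $m(2R)\le5m(R)$ for $R\ge1$.

We call the perturbation \emph{weak below} $L_n$ if the following two conditions hold. The colorings $\sigma_t$ are critical below $L_n$ and agree with $\omega$ below $L_n$, uniformly in $t$. Moreover, $\limsup_nm(\delta L_n)=O(\delta^{0.74})$ as $\delta\to0$.

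\begin{prop}\label{length}
There is a sequence $L_n\le N_n$, tending to infinity, below which the perturbation is weak. Along any subsequence with $L_n/N_n\to0$, the probabilities that $\omega_n$ and $\omega_n'$ cross $B(4L_n)$ horizontally differ by at least a positive constant, for large $n$.
\end{prop}

\begin{proof}
Choose $R_0$ large and $\ell\le1$ such that $\omega_n$ is $(\eps_0/2)$-critical at all scales in $[R_0,\ell N_n]$. Constants may depend on $R_0$.

Suppose for now that all the $\sigma_t$ are $\eps_0$-critical at all scales in $[R_0,R/2]$, and consider a test $z+R\tau$. For a site $x$, let $d\le d'$ be its distances to the nearest and second nearest lines of this test, truncated to the interval $[1,R]$. Let $\bar x$ be its projection on the nearest line. Suppose that the switch at $x$ causes a disagreement on the test. By (c), it is visible at radius $d/2$. When $d'\ge8\max(d,R_0)$, the event $W(3\max(d,R_0),d'/2)$ also occurs around $\bar x$, and these two events are independent. By Lemma \ref{arms}, the probability of a disagreement is therefore at most
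\begin{equation}\label{site}
C\,u_t(d/2)\,(d/d')^{1.2}.
\end{equation}

For dyadic $a\le b$, at most $C_\tau ab$ sites near the test have $d\le a$ and $d'\le b$, since distinct parallel lines are at distance of order $R$. Also $\sum_{b\ge a}ab(a/b)^{1.2}\le Ca^2$, the sum being over dyadic $b$. So the sum of \eqref{site} over $x$ is at most $C_\tau m_t(R)$. As $t$ increases, the cells are switched one at a time, and a composition of bijections is a bijection. Hence, for every $t$,
\begin{equation}\label{agree}
P(\sigma_t\text{ and }\omega\text{ disagree on }z+R\tau)\le C_\tau\,m(R).
\end{equation}

Choose $\theta>0$ such that $\theta\sum C_\tau\le\eps_0/2$, where the sum is over the first $\lceil1/\eps_0\rceil$ tests. Let $L_n$ be the largest power of two with $L_n\le\ell N_n$ and $m(L_n)\le\theta$. It tends to infinity because $q_n\to0$. By \eqref{agree} and induction over dyadic ranges of scales, all the $\sigma_t$ are $\eps_0$-critical at all scales in $[R_0,L_n]$. We may thus apply \eqref{grow} with $R'=L_n$. Summing over dyadic radii gives, for $R\le L_n$,
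\begin{equation}\label{decay}
m_t(R)\le C(R/L_n)^{0.74}\,L_n^2u_t(L_n)+Cq_n .
\end{equation}
Hence $m(R)\le C(R/L_n)^{0.74}+Cq_n$. Together with \eqref{agree}, this shows that the perturbation is weak below $L_n$.

If $L_n/N_n\to0$, then $m(L_n)\ge m(2L_n)/5>\theta/5$ for large $n$. By \eqref{decay} and \eqref{out}, the integral of $L_n^2P(J(2L_n))$ over $t\in[0,1]$ is then bounded below. For each site $x\in B(2L_n)$, the event $J(2L_n)$ around $x$ makes the switch at $x$ pivotal for the crossing of $B(4L_n)$. Russo's formula gives the last assertion.
\end{proof}

\section{Exchanging the perturbation for squares}

In this section, the perturbation is weak below $N=N_n$. We treat the case $\omega\subset\omega'$, and indicate at the end what changes in the other case.

We are also given finitely many \emph{spectators}: local colorings nested in $\omega$ that agree with it below $N$. The coloring $\omega$ may be one of them. Let $g$ be a function, with values in $[1,2]$, of finitely many connection events of the spectators. Let $f$ be the indicator of a finite intersection of connection events. The tests in $f$ and $g$ are fixed tests dilated by $N$.

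Let $\delta>0$ and $\rho=\delta N$. Declare each site $x$ to be a \emph{center} with probability $s/\rho^2$, independently of everything else. Let $\sigma_{t,s}$ be obtained from $\sigma_t$ by filling $B(x,\rho)$ for every center $x$, and put
\[
F(t,s)=E[g\,f(\sigma_{t,s})].
\]

\begin{prop}\label{exchange}
Let $\eps\in(0,1)$. For small $\delta$ and large $n$, there is a number $S=S(\eps,\delta,n)\in[0,1]$, which does not depend on $f$ or $g$, such that
\[
F(0,(1-\eps)S)-o(1)\ \le\ F(1,0)\ \le\ F(0,(1+\eps)S)+o(1).
\]
Here $o(1)$ tends to zero when $n\to\infty$ and then $\delta\to0$.
\end{prop}

\begin{proof}
We shall choose constants $\eta$, $M_1$, $M_2$ and $K$, in this order and in terms of $\eps$ only. Then $\delta$ is taken small and $n$ large. The letters $c,C$ denote absolute constants, while $C'$ may depend on everything except $\delta$, $n$, $t$, $s$ and the site. Put $\mu(t)=m_t(2\rho)$, so that $\int_0^1\mu\le C'\delta^{0.74}$. We only consider $s\le C'\delta^{0.74}$. Our goal is to construct a continuous function $\kappa$, with $0\le\kappa\le C\mu$, such that
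\begin{equation}\label{transport}
|\partial_tF-\kappa(t)\,\partial_sF|\le\eps\,\kappa(t)\,\partial_sF+C'\mu(t)\,\delta^{-0.7}+C'N^2\rho^{-2.9}.
\end{equation}

\medbreak\noindent
\emph{Step 1: the squares do not matter at small scales.}
Put $R_*=\rho\delta^{-0.25}$ and $R^*=\rho\delta^{-0.47}=\delta^{0.53}N$. We claim that for any test $\tau$, the colorings $\sigma_{t,s}$ and $\sigma_t$ agree on $z+R\tau$ with probability $1-o(1)$, uniformly in $z$ and $R\in[\rho,R^*]$.

If $R\le R_*$, a square meets the test with probability at most $C's\delta^{-0.5}=o(1)$. So Lemma \ref{arms} applies to $\sigma_{t,s}$ between the scales $K\rho$ and $R_*$, if $K$ is large enough to ensure locality. For $R_*\le R\le R^*$, add the squares one at a time as $s$ increases. The expected number of centers near the test and within distance $R_*$ of its lines is at most $C's\delta^{-0.47-0.25}\le C'\delta^{0.02}$. The expected number of the other centers near the test is at most $C's\delta^{-0.94}\le C'\delta^{-0.2}$. By (c), each of these causes a disagreement with probability at most $C'(\rho/R_*)^{1.2}=C'\delta^{0.3}$. This proves the claim.

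Thus, for any prescribed $\eps'>0$, we can arrange that $\sigma_{t,s}$ is $\eps'$-critical at all scales in $[K\rho,R^*]$. Now condition on there being no center in $B(x,K\rho)$, an event of probability $1-o(1)$. The range of dependence at a point $y$ is then at most $C'+2|y-x|/K$. So for large $K$, the conditioned coloring is $\eps'$-critical around $x$ at all scales in $[\rho,R^*]$.

\medbreak\noindent
\emph{Step 2: a product formula.}
By property 1, choose an integer $M_1$ such that $2\,\PP(\nu(1,M_1)\ge3)\,\pi(M_2)\le\eta\,\pi(M_1M_2)$ for all $M_2$. Write $M=M_1M_2$ and $\pi=\pi(M)$. By property 3, we can choose an integer $M_2>2M_1$ and nonnegative cylinder functions $\psi_1,\psi_2$ of $A_1=A(1,M_1)$ and $A_2=A(M_2,M)$, of mean one under $\PP$, such that
\[
\EE\big|\pi\psi_1\psi_2-\PP(T\mid\FF_{A_1\cup A_2})\big|\le\eta\pi,\qquad\text{where }T=\{\nu(1,M)\ge2\}.
\]
We take $K\ge16M$.

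Let $d\le d'$ be the distances from a site $x$ to the two nearest lines of the tests in $f$ and $g$, truncated to $[1,R^*]$. In Steps 2 and 3, we fix a site with $d>K\rho$ and condition on there being no center in $B(x,K\rho)$. We transport $A_1,A_2,\psi_1,\psi_2$ and $T$ to the scale $R=4\rho$ around $x$.

Consider a modification $\sigma^-\subset\sigma^+$ which is either the switch at $x$ or the filling of $B(x,\rho)$. Let $\tilde g$ be the value of $g$ after $B(x,M_2R)$ has been deleted in all spectators. Define
\begin{gather*}
e=E[g;\ f(\sigma^-)\ne f(\sigma^+)],\qquad u=u(R/2),\qquad v=v(2MR),\\
y=E[\psi_1;\ I(M_1R),\ \nu(A_1)=2],\qquad y'=E[\tilde g\psi_2;\ V(M_2R),\ \nu(A_2)=2].
\end{gather*}
By independence, $y\le2u$ and $y'\le4v$. We claim that
\begin{equation}\label{product}
|e-\pi yy'|\le C\eta\,\pi uv .
\end{equation}

Let $G=I(R/2)\cap V(2MR)$. This event has probability $uv$ and is independent of all the colorings in $A(R,MR)$. If the modification changes $f$, then $G$ and $T$ occur. We discard the event that $T$ occurs and $\nu(A_1)\ge3$ or $\nu(A_2)\ge3$. We also discard the event that some spectator disagrees with $\sigma_t$ on the crossing clusters of $A_2$. This costs at most $C\eta\pi P(G)$.

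In the remaining configurations, by (b), $f$ changes if and only if
\[
I(M_1R),\quad\nu(A_1)=2,\quad T,\quad\nu(A_2)=2\quad\text{and}\quad V(M_2R)
\]
all hold. In that case, the two crossing clusters of $A_2$ are not joined in $\sigma^-\cap B(MR)$. Each spectator is contained in $\sigma^-$ and has one crossing cluster in each of them, so its two clusters are not joined either. Hence $g=\tilde g$. Lemma \ref{transfer} now lets us replace $1_T$ by $\pi\psi_1\psi_2$, at a cost of $4\eta\pi P(G)$. The inner and outer factors are then independent, and \eqref{product} follows.

We use the same argument twice more, without spectators. We first omit the conditions involving $V$. We then take for the modification the passage from a deleted to a filled $B(x,\rho)$, and use $\tilde g\ge1$. This gives
\begin{equation}\label{two}
u(MR)\le2\pi y+C\eta\pi u,\qquad v(\rho)\le2\pi y'+C\eta\pi v .
\end{equation}

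\medbreak\noindent
\emph{Step 3: comparison at one site.}
We use the subscript $1$ for the switch and $2$ for the filling. By the last part of property 2, $u_2(MR)\ge c\pi$. If $\eta$ is small, \eqref{two} gives $c\le y_2\le2$.

For the switch, combine \eqref{two} with \eqref{out}, applied to $\sigma_t$ from a large constant scale onward. Since the constant in \eqref{out} is absolute, the term $C\eta u_1$ can be absorbed, and
\begin{equation}\label{inner}
y_1/2\le u_1\le Cy_1+C'q_n\rho^{-2.9}.
\end{equation}
Likewise, combine \eqref{two} with \eqref{in}, taking $R_1=d/2$. By (c) and Lemma \ref{arms}, $v(d/2)\le C(d/d')^{1.2}$. Hence
\begin{equation}\label{outer}
v\le Cy'+C'\beta(x),\qquad\text{where }\beta(x)=(\rho/d)^{2.9}(d/d')^{1.2}.
\end{equation}

The numbers $y_1$ and $y_2$ only involve $\sigma_t$ near $x$. They do not depend on $x$, $s$, $f$ or $g$, and they are polynomials in $t$. We define
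\[
\kappa(t)=\rho^2y_1/y_2 .
\]
Since $\rho^2u_1\le\mu$, we have $\kappa\le C\mu$. By \eqref{product},
\[
|e_1-\kappa\rho^{-2}e_2|\le C\eta\,\pi u_1v,\qquad \pi y_1y'\le\kappa\rho^{-2}e_2+C\eta\,\pi u_1v .
\]
By \eqref{inner} and \eqref{outer}, $\pi u_1v\le C\pi y_1y'+C'u_1\beta(x)+C'\rho^{-2.9}$. Taking $\eta$ to be a small enough multiple of $\eps$, we conclude that
\begin{equation}\label{onesite}
|e_1-\kappa\rho^{-2}e_2|\le\tfrac{\eps}{2}\,\kappa\rho^{-2}e_2+C'\mu\rho^{-2}\beta(x)+C'\rho^{-2.9}.
\end{equation}

\medbreak\noindent
\emph{Step 4: summation over the sites.}
By Russo's formula, $\partial_tF$ is the sum over $x$ of the effects of a switch, and $\rho^2\partial_sF$ is the sum of the effects of a filling, each weighted by $g$. Only $O(N^2)$ sites contribute. Call $x$ \emph{exceptional} if $d\le K\rho$ or if there is a center in $B(x,K\rho)$, where $x$ itself is not counted in the case of $\partial_sF$.

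The non-exceptional contributions are $e_1$ and $e_2$, multiplied by two probabilities whose ratio is $1-s/\rho^2$. So \eqref{onesite} holds for them with $\eps$ in place of $\eps/2$. For dyadic $a<R^*$, the sum of $(d/d')^{1.2}$ over the sites with $a\le d<\min(2a,R^*)$ is at most $C'a^2+C'Na(a/R^*)^{1.2}$. Adding the sites with $d=R^*$, we find
\[
\rho^{-2}\sum_{x:\,d>K\rho}\beta(x)\le C'\Big(1+\frac N\rho\Big(\frac\rho{R^*}\Big)^{1.2}+\frac{N^2}{\rho^2}\Big(\frac\rho{R^*}\Big)^{2.9}\Big)\le C'\delta^{-0.637}.
\]

It remains to bound the exceptional contributions. Group the sites into boxes $b$ of side $\rho$. Let $V_b$ be the event $V(4K\rho)$ around the center of $b$. It occurs whenever a modification at a site of $b$ changes $f$. It is independent of the variables in the concentric box $\hat b$ of radius $2K\rho$. Apply (c) and Lemma \ref{arms} up to the nearest line, and then around that line. This gives $P(V_b)\le C'\min(1,(\rho/d')^{1.2})$, with $d'$ taken at the center of $b$. Therefore
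\begin{equation}\label{boxes}
\sum_bP(V_b)\le C'\delta^{-1.436},\qquad\sum_{b:\ \hat b\text{ meets a line}}P(V_b)\le C'\delta^{-0.436}.
\end{equation}
Let $\gamma_b=1$ if $\hat b$ meets a line, and $\gamma_b=s$ otherwise. The exceptional contribution of $b$ to $\kappa\,\partial_sF$ is clearly at most $C'\mu\gamma_bP(V_b)$. Let us prove the same bound for $\partial_tF$.

The value $f(\sigma_{t,s})$ is a function of connection events of $\sigma_t$, for tests that involve the squares. Condition on the centers in $\hat b$, and add the four lines of each of their squares to our list of lines, with multiplicity. Let $\hat d\le\hat d'$ be the two smallest distances from $x\in b$ to these lines, truncated to $[1,\rho]$. As in \eqref{site}, the switch at $x$ changes $f$ with conditional probability at most
\[
C'u_t(\hat d/2)\,(\hat d/\hat d')^{1.2}\,P(V_b).
\]
For $1\le a\le a'\le\rho$, the expected number of exceptional $x\in b$ with $\hat d\le a$ and $\hat d'\le a'$ is at most $C'\gamma_b\,aa'$. Indeed, the number of centers in $\hat b$ has second moment $O(s)$. A line has $O(a\rho)$ sites of $b$ within distance $a$, which settles the case $a'\ge\rho/2$. For smaller $a'$, a pair of perpendicular lines accounts for $O(aa')$ sites. A pair of parallel lines at distance at most $2a'$ accounts for $O(a\rho)$ sites, and the expected number of such pairs is $O(sa'/\rho)$. Summing over dyadic $a$ and $a'$ gives the bound $C'\mu\gamma_bP(V_b)$.

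By \eqref{boxes}, the exceptional contributions add up to at most
\[
C'\mu\,(s\delta^{-1.436}+\delta^{-0.436})\le C'\mu\,\delta^{-0.7}.
\]
This proves \eqref{transport}.

\medbreak\noindent
\emph{Step 5: integration.}
Put $S=\int_0^1\kappa\le C'\delta^{0.74}$ and $s_\pm(t)=(1\pm\eps)\int_t^1\kappa$. By \eqref{transport}, the derivative of $F(t,s_+(t))$ is at most $C'\mu(t)\delta^{-0.7}+C'N^2\rho^{-2.9}$, and the derivative of $F(t,s_-(t))$ is at least the negative of this quantity. Its integral over $[0,1]$ is at most $C'\delta^{0.04}+C'N^2\rho^{-2.9}=o(1)$. Both curves end at $(1,0)$, so the proposition follows.
\end{proof}

When $\omega'\subset\omega$, we delete the squares instead of filling them, and the spectators contain $\omega$. We define $\tilde g$ by filling $B(x,M_2R)$. In Step 2, the two clusters are joined in $\sigma^+$, hence in every spectator, so that again $g=\tilde g$. Both derivatives of $F$ change sign, and the proposition holds with the roles of $1-\eps$ and $1+\eps$ exchanged.

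\section{The alternative}

We now prove Theorem \ref{main}. The proposed limit is determined by the $\lambda_j$, so we are free to pass to subsequences. We start with the critical member of the chain, and add the others one at a time, first going up and then going down. Once a member has a degenerate limit, all further members in that direction have the same limit, by monotonicity, and we leave them aside.

The induction hypothesis is that the members retained so far are critical below $N_n$, that they agree with each other below $N_n$, and that their connection events at scale $N_n$ converge jointly to those of the triangular lattice, with finite parameters. Let $\omega$ be the last member in the current direction, and $\lambda_0$ its parameter. Let $\omega'$ be the next one, and let $\varphi(\lambda)$ be the limit of its probability of crossing the square. We treat $\omega\subset\omega'$, the other case being symmetric. Let $L_n$ be given by Proposition \ref{length}. Along a subsequence, there are two possibilities.

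\medbreak\noindent
\textbf{The ratio $L_n/N_n$ is bounded below.}
The perturbation is then weak below $N_n$. In particular $\omega'$ is critical below $N_n$ and agrees with $\omega$ below $N_n$. We apply Proposition \ref{exchange}, with the retained members as spectators.

Fix $\delta$. As $n\to\infty$, the rescaled centers converge to a Poisson process of intensity $s/\delta^2$. Given the centers, $f(\sigma_{0,s})$ is a function of finitely many connection events of $\omega$. Compare with slightly larger and slightly smaller squares, and use the induction hypothesis and property 5. We find that $F(0,s)$ converges to a continuous non-decreasing function $\Phi_\delta(s)$, locally uniformly in $s$. This function depends on $f$, $g$ and the parameters of the retained members, but not on the model.

Now do the same on the triangular lattice, with these parameters and with a new parameter $a>\lambda_0$. By properties 1 and 5, $m(R)\le C'(R/N)^{0.74}$, so this perturbation is weak below $N$. The earlier steps of the triangular chain are weak for the same reason. Let $F^a$ be the limit of $F(1,0)$, which is continuous in $a$, and let $S(a)$ be the number constructed in Proposition \ref{exchange}.

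On this lattice, $\sigma_t$ is Bernoulli percolation with parameter $\lambda_0+t(a-\lambda_0)$. A switch changes its hexagon with probability $(a-\lambda_0)r(N)$, independently of the other cells. A change of variable gives $S(a)=\int_{\lambda_0}^a\hat\kappa$, where the function $\hat\kappa$ does not depend on $a$. By \eqref{inner} and property 5,
\[
\hat\kappa\asymp\rho^2\,r(N)\,\alpha(\rho)
\]
on any compact interval, with constants that do not depend on $\eps$, once $\delta$ is small and $n$ is large. So, given $\lambda_0<a<b$, we can choose $\eps$ such that
\[
S(b)\ge\Big(\frac{1+\eps}{1-\eps}\Big)^2S(a).
\]

The number $S$ attached to our own model then satisfies at least one of
\[
(1+\eps)S\le(1-\eps)S(b)\qquad\text{and}\qquad(1-\eps)S\ge(1+\eps)S(a).
\]
Apply Proposition \ref{exchange} to both models. The first inequality gives $F(1,0)\le F^b+o(1)$ for every $f$ and $g$. The second gives $F(1,0)\ge F^a-o(1)$ for every $f$ and $g$.

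The crossing of the square, with $g=1$, decides between them. If $b<\lambda$, the first inequality is impossible for small $\delta$ and large $n$. If $a>\lambda$, the second is impossible. For finite $\lambda$, we let $a$ and $b$ tend to $\lambda$ from either side and get $F(1,0)\to F^\lambda$. (When $\lambda=\lambda_0$, the lower bound is just monotonicity.) The products $gf$ determine the joint law of all connection events, so the induction hypothesis extends to $\omega'$. For $\lambda=\infty$, we get $\liminf F(1,0)\ge F^a$ for all $a$, and the limit of $\omega'$ is degenerate.

\medbreak\noindent
\textbf{The ratio $L_n/N_n$ tends to zero.}
Then $\omega/L_n$ converges to critical percolation, and the perturbation is weak below $L_n$. We apply the preceding argument at the scale $L_n$, without spectators. Along a further subsequence, $\omega'/L_n$ converges to some $\omega_\infty(\lambda')$. The last assertion of Proposition \ref{length} shows that $\lambda'>0$.

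By property 5, if $C$ is large, then for large $n$ every axis-parallel rectangle with sides $CL_n$ and $3CL_n$ is crossed lengthwise by $\omega'$ with probability as close to one as we wish. Such crossings define a bond percolation on a grid of mesh $2CL_n$, with bounded range of dependence, whose open paths contain black paths. Since $N_n/L_n\to\infty$, the Peierls argument shows that every quad at scale $N_n$ is crossed with probability tending to one. Thus $\lambda=\infty$ and the limit is $\omega_\infty(\infty)$.

In the decreasing case, $\lambda'<0$, so annuli $A(z;CL_n,2CL_n)$ are crossed with arbitrarily small probability. The Peierls argument then excludes macroscopic black paths, and the limit is $\omega_\infty(-\infty)$.

\medbreak
This completes the induction. Quads with axis-parallel sides are dense among all quads, so joint convergence of their crossing events gives convergence in the quad-crossing topology.\qed

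\section{Informal discussion}

The assumption that the perturbation acts with small probability cannot be removed. Start with critical percolation on the honeycomb cells, and draw a black segment between the centers of any two adjacent white hexagons. This rule is local, periodic and monotone, and the segments never touch a black hexagon. In the limit, a quad is crossed exactly when the original coloring has a black or a white crossing. This law is scale invariant and crosses a square with probability strictly between $1/2$ and $1$, so it is not in the near-critical family. Domination of critical percolation and spatial independence therefore do not characterize this family. The example is also the reason why we count clusters, rather than only recording crossings.

Monotonicity enters the proof because it prevents cancellations between pivotal effects. This is why a qualitative mixing property suffices, with no estimate of its rate. The induction step applies at any finite parameter. Hence a small addition followed by a small deletion also leads to some $\omega_\infty(\lambda)$, as long as the intermediate limit is not degenerate. We have not treated perturbations in which two large effects of opposite signs nearly cancel.

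Finally, the theorem takes convergence at the critical point as its input. It is stated for crossing events and for laws averaged over all the randomness, so it does not include the quenched statement of \cite{O3}. It also leaves open how $\lambda$ depends on the microscopic parameter. At this level of generality that is unavoidable, since the parameter can be changed at will.

\end{document}
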